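\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tam}{\mathrm{Tam}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\dd}{\mathrm{d}}

\title{Tamagawa products and integral forms on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Tamagawa product of an elliptic curve over $\Q$ is conjectured to grow more slowly than any power of the conductor $N$. We prove that it is $O(N^{13/4+\eps})$ for all elliptic curves, with no restriction on additive reduction. For semistable curves we lower Pasten's exponent from $11/2$ to $9/4$, and to $3/2$ if the number of bad primes is even. The exponent in his bound for the number of divisors of $abc$ goes down from $8/3$ to $3/2$. These results come from a new lower bound for the Petersson norm of an integral form on a Shimura curve, obtained by intersecting the form with one of its Hecke translates.
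\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Let $E$ be an elliptic curve over $\Q$, with conductor $N$ and minimal discriminant of absolute value $\Delta$. Write $\M$ for its set of primes of multiplicative reduction, and $\Tam(E)$ for the product of its local Tamagawa numbers. We introduce the product of valuations
\[
V(E)=\prod_{p\in\M} v_p(\Delta).
\]
A Tamagawa number at an additive prime is at most $4$. Hence $\Tam(E)\leqslant 4^{\omega(N)}V(E)$, where $\omega(N)$ counts the prime factors of $N$.

A folklore conjecture \cite[Conjecture 1.14]{Pa1} predicts that $\Tam(E)\ll_\eps N^\eps$ for every $\eps>0$. The best results we know of in this direction are due to Pasten \cite[Theorems 1.11, 1.12 and 1.15]{Pa1}. Here $d(n)$ is the number of divisors of $n$, and $\rad(n)$ is its radical.

\begin{thm}[Pasten]\label{thm:pasten}
If $E$ is semistable, then $V(E)\ll_\eps N^{11/2+\eps}$. If $E$ is semistable outside a finite set $S$ and $|\M|\geqslant 2$, then $\Tam(E)\ll_{S,\eps}N^{11/2+\eps}$. If $a+b=c$ are coprime positive integers, then $d(abc)\ll_\eps\rad(abc)^{8/3+\eps}$.
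\end{thm}

This leaves open whether $\Tam(E)$ is bounded by a fixed power of $N$ for all elliptic curves. We show that it is, and we lower all the exponents above. Put
\[
\theta(s)=1\quad\text{for $s$ even},\qquad \theta(s)=\frac{s}{s-1}\quad\text{for $s\geqslant 3$ odd}.
\]

\begin{thm}\label{thm:main}
Let $\eps>0$.
\begin{itemize}
\item[(i)] Every elliptic curve $E$ over $\Q$ satisfies $V(E)\ll_\eps N^{13/4+\eps}$ and $\Tam(E)\ll_\eps N^{13/4+\eps}$.
\item[(ii)] Every semistable elliptic curve $E$ over $\Q$ satisfies $V(E)\ll_\eps N^{9/4+\eps}$. More precisely, if it has $s\geqslant 2$ bad primes, then uniformly in $s$,
\[
V(E)\ll_\eps N^{\frac32\theta(s)+\eps}.
\]
\end{itemize}
\end{thm}

Applying the method to Frey curves gives the following.

\begin{coro}\label{coro:abc}
For all coprime positive integers with $a+b=c$ and every $\eps>0$,
\[
\prod_{p\mid abc}v_p(abc)\leqslant d(abc)\ll_\eps \rad(abc)^{3/2+\eps}.
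\]
\end{coro}

The conjectural bound $N^\eps$ is not proved here. Part (i) of Theorem \ref{thm:main} uses the recent preprint of Chi, Liu and Nie \cite{CLN}, which proves that the Manin constant is $\pm1$. No other result of this paper depends on it.

\subsection{Products of valuations}

The Tamagawa product appears in the Birch and Swinnerton-Dyer formula. De Weger \cite{dW} and Hindry \cite{Hi} observed that Szpiro's conjecture $\log\Delta\ll\log N$ would imply $\Tam(E)\ll_\eps N^\eps$. The known bounds are much weaker: $\log\Delta\ll N\log N$ by Murty and Pasten \cite{MP}, recently improved by Pasten \cite{Pa2} to $N\log\log N$. Such bounds control each valuation by a power of $N$. They do not give a polynomial bound for the product, since the number of factors is unbounded.

Pasten's approach, which we follow, compares two parametrizations of $E$. Let $D$ be a product of an even number of primes of $\M$, and write $N=DM$. By the Jacquet--Langlands correspondence, $E$ is a quotient of the Jacobians of both $X_0(N)$ and the Shimura curve $X_0^D(M)$. Ribet and Takahashi \cite{RT} showed that the ratio of the two degrees is essentially $\prod_{p\mid D}v_p(\Delta)$. The same ratio is essentially the ratio of the squared Petersson norms of the pullbacks of a N\'eron differential. The norm on $X_0(N)$ is well understood. One therefore has to show that an integral form on $X_0^D(M)$ cannot be too small, on a curve where there are no Fourier expansions.

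\subsection{Integral forms on Shimura curves}

Let $D>1$ be a product of an even number of distinct primes, let $M$ be prime to $D$, and put $N=DM$. Let $F$ be a nonzero regular differential on $X_0^D(M)$, defined over $\Q$. Writing $F=F(\tau)\dd\tau$ on the upper half-plane $\HH$, its Petersson norm is given by
\[
\|F\|^2=\int_{\Gamma_0^D(M)\backslash\HH}|F(\tau)|^2\,\dd x\,\dd y .
\]
For each prime $p$, let $|F|_p$ be the $p$-adic size of $F$ relative to the semistable model of the Jacobian, as defined in Section \ref{subsec:size}. If $M$ is squarefree, then $F$ is integral in the sense of \cite{Pa1} exactly when $|F|_p\leqslant1$ for every $p$.

\begin{thm}\label{thm:norm}
There is an absolute constant $C$ such that
\[
\|F\|\prod_p|F|_p\gg N^{-1/4}(\log N)^{-C}.
\]
\end{thm}

The idea is that $F$ never comes alone. A Hecke translate of $F$ has the same norm, is nearly as integral, and shares few zeros with $F$. Two small sections of a line bundle with few common zeros force its arithmetic self-intersection to be large. The self-intersection of the Hodge bundle is known, and this bounds $F$ from below.

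\medskip
\noindent\textit{Remark.} We relate this to earlier work.
\begin{itemize}
\item[(i)] Pasten \cite[Theorem 1.6]{Pa1} proved that $\|F\|\gg_\eps N^{-5/6-\eps}M^{-1/2}$ for integral forms. He evaluates $F$ at a CM point of small height, and compares the supremum norm with the $L^2$-norm. We use neither CM points nor bounds for the supremum norm.
\item[(ii)] Comparing small sections with a self-intersection number is the principle behind Zhang's theorem on successive minima \cite{Zh}. That principle needs pointwise bounds, whereas we only control an $L^2$-norm. Section \ref{sec:arch} passes from one to the other at the cost of an absolute constant.
\item[(iii)] The constant $3/2$ comes from the height formula of Kudla, Rapoport and Yang \cite{KRY}, which we use in the form given by Yuan \cite{Y1}. It agrees with the asymptotic $\omega^2\sim 3g\log N$ for $X_0(N)$, due to Abbes, Michel and Ullmo \cite{AU,MU}.
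\item[(iv)] Section \ref{sec:degrees} reworks the arguments of Ribet--Takahashi \cite{RT}, Takahashi \cite{Ta}, Papikian--Rabinoff \cite{PR} and Pasten \cite{Pa1}. We include it because we need a version with absolute constants that allows arbitrary additive reduction and allows $M$ to be prime.
\end{itemize}

\subsection{Organization of this article}

Section \ref{sec:ground} fixes the normalizations and recalls the facts we need on the Hodge bundle. Section \ref{sec:hecke} bounds the number of zeros shared by a form and its Hecke translate. Section \ref{sec:finite} constructs a metric for which both are integral. Section \ref{sec:arch} treats the archimedean place and proves Theorem \ref{thm:norm}. Modular degrees are compared in Section \ref{sec:degrees}. Theorem \ref{thm:main} is proved in Section \ref{sec:tam}, and Corollary \ref{coro:abc} in Section \ref{sec:abc}.

\section{Groundwork}\label{sec:ground}

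Implied constants are absolute unless a subscript says otherwise. The letter $C$ denotes an absolute constant that may change from line to line. We normalize $|p|_p=1/p$. Until the end of Section \ref{sec:arch}, the data $D$, $M$, $N$ and $F$ are as in Theorem \ref{thm:norm}.

\subsection{Shimura curves}

Let $B$ be the indefinite quaternion algebra over $\Q$ of discriminant $D$. By Chebyshev's estimates, we can choose a prime $\ell\nmid N$ with
\begin{equation}\label{eq:ell}
7+\log N\leqslant \ell\ll\log N .
\end{equation}
Choose also a prime $\ell_0\geqslant5$ not dividing $N\ell$. It only serves to remove elliptic points, and its size plays no role.

Let $X$ and $Y$ be the Shimura curves of discriminant $D$ and respective levels $\Gamma_0(M)\cap\Gamma_1(\ell_0)$ and $\Gamma_0(M\ell)\cap\Gamma_1(\ell_0)$. They are smooth, projective and geometrically connected over $\Q$, and are uniformized by torsion-free groups. The Hecke correspondence at $\ell$ is given by two \'etale maps $\pr_1,\pr_2:Y\to X$ of degree $\ell+1$. We view $F$ as a differential on $X$ and put
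\[
F_1=\pr_1^*F,\qquad F_2=\pr_2^*F,\qquad n=\deg\Omega^1_Y .
\]

Let $\nu$ be the hyperbolic area measure, and $\mu$ its multiple of mass one on $Y(\C)$. The archimedean norm on differentials is $\|\dd\tau\|_\infty=2\,\mathrm{Im}\,\tau$. The two translates have the same mean square
\[
\sigma^2=\int_{Y(\C)}\|F_1\|_\infty^2\,\dd\mu=\int_{Y(\C)}\|F_2\|_\infty^2\,\dd\mu .
\]
The area of $\Gamma_0^D(M)\backslash\HH$ is at least $\frac\pi3\varphi(D)M\gg N/\log\log N$. Therefore
\begin{equation}\label{eq:area}
\|F\|^2\gg \frac{N\sigma^2}{\log\log N}.
\end{equation}

\subsection{The $p$-adic size of a differential}\label{subsec:size}

Identify $F$ with an invariant differential on the Jacobian $J$ of $X_0^D(M)$. Let $K$ be a finite extension of the completed maximal unramified extension of $\Q_p$, with ring of integers $R$. Take $K$ large enough that $J$ is semistable over $K$ and that the curve has a $K$-point.

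We define $|F|_p$ as the least $|\lambda|_p$, for $\lambda\in K^\times$, such that $F/\lambda$ extends to the N\'eron model of $J$ over $R$. It does not depend on $K$, and it equals $1$ for almost all $p$. The same definition applies to an invariant differential on any abelian variety over $\Q$. We write
\[
\kappa=\prod_p|F|_p .
\]

\begin{lemma}\label{lem:disc}
Let $\phi:\Spec R[[t]][1/p]\to X_0^D(M)_K$ be a $K$-morphism, and write $\phi^*F=g(t)\,\dd t$. Then all coefficients of $g$ have absolute value at most $|F|_p$.
\end{lemma}

\begin{proof}
After scaling, we may assume that $F$ extends to the N\'eron model $\mathcal J$ over $R$. Compose $\phi$ with an Abel--Jacobi map. Let $\mathcal O$ be the localization of $R[[t]]$ at the prime generated by a uniformizer of $R$. This is a discrete valuation ring with the same uniformizer as $R$, and its residue field $\overline\F_p((t))$ is separable over $\overline\F_p$. By \cite[\S7.2, Theorem 1]{BLR}, the map extends to $\Spec\mathcal O\to\mathcal J$. The derivation $\partial/\partial t$ preserves $\mathcal O$, so $g$ lies in $\mathcal O\cap R[[t]][1/p]=R[[t]]$.
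\end{proof}

\subsection{Arithmetic intersections}\label{subsec:arakelov}

We use metrized line bundles $\overline L=(\Omega^1_Y,(\|\cdot\|_v)_v)$ of the following kind. The finite norms come from a $\Q$-line bundle on a normal projective model of $Y$ which is nef on the fibres, except that finitely many of them may be multiplied by positive constants. The archimedean norm is smooth, and its curvature $c_1(\overline L)$ is a non-negative measure, of mass $n$. We write $h_{\overline L}$ for the absolute height on $Y(\overline\Q)$ and $\overline L^2$ for the self-intersection. We need three standard facts.

\begin{itemize}
\item[(A1)] Multiplying the norm at one place by a constant $e^{-a}$ adds $a$ to all heights, and $2na$ to $\overline L^2$.
\item[(A2)] Let $\overline L'$ be obtained by multiplying the archimedean norm by $e^{-f}$, with $f$ smooth. This adds to the height of a point the mean of $f$ over its conjugates, and
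\[
\overline L'^2=\overline L^2+\int_{Y(\C)} f\,\bigl(c_1(\overline L)+c_1(\overline L')\bigr).
\]
\item[(A3)] Let $G$ be a nonzero section over $\Q$, with norm at most $1$ at all finite places and at most $T$ at infinity. Then
\[
\overline L^2\geqslant\sum_{y\in Y(\overline\Q)}\ord_y(G)\,h_{\overline L}(y)-n\log T .
\]
Moreover $h_{\overline L}(y)\geqslant-\log T$ whenever $G(y)\neq0$.
\end{itemize}
The inequality in (A3) follows by computing $\overline L^2$ with the section $G$. The vertical part of its divisor is effective, so it contributes non-negatively.

\subsection{The Hodge bundle}

Let $\mathcal X$ be the canonical model of $X_0^D(1)$ over $\Z$. Let $\overline{\mathcal L}$ be its arithmetic Hodge bundle \cite[\S1.1]{Y1}, a $\Q$-line bundle with archimedean norm $\|\cdot\|_\infty$. At any sufficiently small level that is maximal at $p$, the canonical model over $\Z_p$ is smooth if $p\nmid D$ and semistable if $p\mid D$. The pullback of $\mathcal L$ to this model is the relative dualizing sheaf.

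The height formula \cite[Theorem 1.1]{Y1} states that
\[
\frac{\overline{\mathcal L}^2}{2\deg\mathcal L_\Q}=-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12+\sum_{p\mid D}\frac{3p-1}{4(p-1)}\log p .
\]
Consequently
\begin{equation}\label{eq:yuan}
\frac{\overline{\mathcal L}^2}{\deg\mathcal L_\Q}=\frac32\log D+O(\log\log D).
\end{equation}

The Kodaira--Spencer map identifies $\overline{\mathcal L}$ with the determinant of the Hodge bundle of the universal abelian surface, shifted in height by $\frac12\log D+O(1)$; see \cite[Theorem 2.2]{Y2} and \cite[\S1.2]{Y1}. Hence $\mathcal L$ is nef on the fibres. Since stable Faltings heights of abelian surfaces are bounded below \cite{Fa}, we also have
\begin{equation}\label{eq:bost}
h_{\overline{\mathcal L}}(x)\geqslant -C\qquad\text{for all }x\in X_0^D(1)(\overline\Q).
\end{equation}

\section{Hecke translates}\label{sec:hecke}

We first show that $F_1$ and $F_2$ have few common zeros. The reason is that Hecke orbits are nearly trees.

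\begin{lemma}\label{lem:common}
We have
\[
\sum_{y\in Y(\C)}\min(\ord_yF_1,\ord_yF_2)\leqslant\frac{2n}{\ell+1}.
\]
\end{lemma}

\begin{proof}
Write $X(\C)=\Gamma\backslash\HH$. For a suitable $g\in B^\times$ of reduced norm $\ell$, put $\Gamma'=g^{-1}\Gamma g$ and $\Gamma''=\Gamma\cap\Gamma'$. Then $Y(\C)=\Gamma''\backslash\HH$, and the maps $\pr_i$ are the projections to $\Gamma\backslash\HH$ and to $\Gamma'\backslash\HH\simeq X(\C)$. Consider the bipartite graph with vertex set $X(\C)\sqcup X(\C)$ and edge set $Y(\C)$, in which $y$ joins $\pr_1(y)$ to $\pr_2(y)$.

The groups $\Gamma$ and $\Gamma'$ fix the two ends of an edge in the Bruhat--Tits tree $\mathcal T$ of $\mathrm{PGL}_2(\Q_\ell)$. By strong approximation, each is transitive on the edges at its vertex, with edge stabilizer $\Gamma''$. The group $\Lambda$ that they generate is therefore the amalgam $\Gamma*_{\Gamma''}\Gamma'$, and $\mathcal T$ is its tree \cite[I.4]{Se}.

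It follows that the component of our graph containing the image of $\tau\in\HH$ is $\Lambda_\tau\backslash\mathcal T$, where $\Lambda_\tau$ is the stabilizer of $\tau$. The vertex stabilizers in $\Lambda$ act freely on $\HH$. So $\Lambda_\tau$ acts freely on $\mathcal T$, and is a free group. It is also abelian, being a group of rotations about $\tau$. Thus every component has at most one cycle, and a finite set $S$ of vertices spans at most $|S|$ edges.

Let $S_k$ be the set of vertices, in both copies of $X(\C)$, at which $F$ vanishes to order at least $k$. Since the maps $\pr_i$ are \'etale, the sum to be estimated is the sum over $k\geqslant1$ of the number of edges spanned by $S_k$. It is at most $\sum_k|S_k|=2\deg\Omega^1_X=2n/(\ell+1)$.
\end{proof}

A zero of $F_1$ of high order could still be a simple zero of $F_2$. We avoid this by moving in the pencil that they span.

\begin{lemma}\label{lem:pencil}
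There is an integer $1\leqslant t\leqslant\ell$ such that $G=F_1-tF_2$ is nonzero and
\[
\sum_{F_2(y)=0}\ord_y(G)\leqslant\frac{6n}{\ell}.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the greatest common divisor of the divisors of $F_1$ and $F_2$. By Lemma \ref{lem:common}, $\deg Z\leqslant 2n/\ell<n$. So $\rho=F_1/F_2$ is a non-constant map $Y\to\mathbf P^1$, of degree at most $n$. The divisor of $F_1-tF_2$ is $Z+\rho^*(t)$, and the zeros that it shares with $F_2$ lie in the support of $Z$.

Let $e_y$ be the ramification index of $\rho$ at $y$. As $t$ varies, the multiplicities of $\rho^*(t)$ on the support of $Z$ add up to at most
\[
\sum_{y\in\operatorname{supp}Z}e_y\leqslant\deg Z+\sum_y(e_y-1)\leqslant n+3n,
\]
by the Riemann--Hurwitz formula. One of the $\ell$ values of $t$ therefore contributes at most $4n/\ell$.
\end{proof}

\section{Finite places}\label{sec:finite}

Put $M'=M\ell$. A point of $Y$ carries an isogeny $A\to A'$ of abelian surfaces with quaternionic multiplication, cyclic of level $M'$. Its source and target define two maps $\beta_1,\beta_2:Y\to X_0^D(1)$. The moduli space of such isogenies is finite over $\mathcal X$ through either map \cite{Bu}. Let $\mathcal Y$ be its normalization in $Y$.

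The bundles $\overline L_i=\beta_i^*\overline{\mathcal L}$ on $\mathcal Y$ both have generic fibre $\Omega^1_Y$ and archimedean norm $\|\cdot\|_\infty$. We denote their $p$-adic norms by $\|\cdot\|_{i,p}$.

\subsection{Local estimates}

\begin{lemma}\label{lem:local}
For every prime $p$, at every point of $Y(\overline\Q_p)$, and for $i=1,2$,
\[
|M'|_p\leqslant\frac{\|\cdot\|_{1,p}}{\|\cdot\|_{2,p}}\leqslant|M'|_p^{-1}
\qquad\text{and}\qquad
\|F_i\|_{1,p}\,\|F_i\|_{2,p}\leqslant|F|_p^2\,|M'|_p^{-1}.
\]
\end{lemma}

\begin{proof}
The forms and the norms are pulled back from level $\Gamma_0(M')$. We may therefore replace the auxiliary level at $\ell_0$ by one that is sufficiently small and prime to $p$.

Each inequality bounds a section of a $\Q$-line bundle on a normal model. Such a bound holds everywhere once it holds at the generic points of the special fibre. So it suffices to treat points $y$ reducing into a dense open subset of that fibre. Let $K$ and $R$ be as in Section \ref{subsec:size}, with $y\in Y(K)$.

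\emph{Suppose that $p\nmid M'$.} Both norms are then defined by the dualizing sheaf of the canonical model, so they agree. We may assume that $y$ reduces to a smooth point. The completed local ring there is $R[[t]]$, with $y$ given by $t=0$, and $\dd t$ has norm one. Lemma \ref{lem:disc} gives $\|F_i\|_{1,p}\leqslant|F|_p$, as required.

\emph{Suppose that $p^k\,\|\,M'$ with $k\geqslant1$.} Since $\beta_1$ is finite, we may assume that $y=(A\to A')$ has ordinary reduction. As $B$ splits at $p$, we have $A[p^\infty]=H^2$ and $A'[p^\infty]=H'^2$, where $H$ and $H'$ are ordinary $p$-divisible groups of height two and dimension one.

By Serre--Tate theory \cite[Theorem 2.1]{Ka1}, the deformation spaces of the reductions of $A$ and $A'$ are copies of $\widehat{\mathbf G}_m$, with coordinates $q$ and $q'$. Thus
\[
\|\dd q/q\|_{1,p}=\|\dd q'/q'\|_{2,p}=1 .
\]
For suitable generators, the reduction of the isogeny $H\to H'$ is multiplication by $p^a$ on the multiplicative parts and by $p^b$ on the \'etale parts, with $a+b=k$. It lifts to a pair of deformations if and only if $q^{p^a}=q'^{\,p^b}$.

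Let $q_0$ and $q_0'$ be the coordinates of $A$ and $A'$. The pair
\[
q=q_0(1+t)^{p^b},\qquad q'=q_0'(1+t)^{p^a}
\]
satisfies the lifting condition, and so defines an isogeny over $R[[t]]$. After inverting $p$, its kernel is cyclic of level $M'$, because this holds at $t=0$ and the base is connected. We obtain a morphism $\Spec R[[t]][1/p]\to Y_K$ sending $t=0$ to $y$.

At $t=0$ we have $\dd q/q=p^b\,\dd t$ and $\dd q'/q'=p^a\,\dd t$. Hence $\dd t$ spans the cotangent line at $y$, and
\[
\|\dd t\|_{1,p}=p^b,\qquad\|\dd t\|_{2,p}=p^a .
\]
This proves the first assertion. By Lemma \ref{lem:disc}, $F_i=g(t)\,\dd t$ with $|g(0)|_p\leqslant|F|_p$, which proves the second.
\end{proof}

\subsection{The chosen metric}

Lemma \ref{lem:local} suggests treating the two ends of the isogeny symmetrically. Let $\overline L$ be $\Omega^1_Y$ with the archimedean norm $\|\cdot\|_\infty$ and the finite norms
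\[
\|\cdot\|_p=|F|_p^{-1}\,|M'|_p^{1/2}\,\bigl(\|\cdot\|_{1,p}\,\|\cdot\|_{2,p}\bigr)^{1/2}.
\]

\begin{prop}\label{prop:finite}
The sections $F_1$ and $F_2$ of $\overline L$ have norm at most $1$ at all finite places. Moreover $h_{\overline L}\geqslant\log\kappa-C$, and
\[
\frac{\overline L^2}{n}\leqslant\frac32\log N+2\log\kappa+O(\log\log N).
\]
\end{prop}

\begin{proof}
The first claim is Lemma \ref{lem:local}. By (A1), $\overline L$ is $\frac12(\overline L_1+\overline L_2)$ with all heights shifted by $\log\kappa+\frac12\log M'$. So the bound on heights follows from \eqref{eq:bost}, and
\[
\overline L^2=\tfrac14(\overline L_1+\overline L_2)^2+n\log M'+2n\log\kappa .
\]
By the projection formula and \eqref{eq:yuan},
\[
\overline L_1^2=\overline L_2^2=n\bigl(\tfrac32\log D+O(\log\log D)\bigr).
\]
By Lemma \ref{lem:local}, the difference $\overline L_2-\overline L_1$ is a vertical $\Q$-divisor bounded above by the divisor of the integer $M'$. Since $L_1$ is nef on the fibres, it follows that
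\[
\overline L_1\cdot\overline L_2\leqslant\overline L_1^2+n\log M' .
\]
Altogether, $\overline L^2/n\leqslant\frac32\log(DM')+2\log\kappa+O(\log\log D)$. We conclude by \eqref{eq:ell}.
\end{proof}

\section{The archimedean place}\label{sec:arch}

\subsection{From mean squares to pointwise bounds}

Dividing the archimedean norm by the supremum of $\|F\|_\infty$ could cost a power of $N$. We divide it instead by a local average, chosen so that the curvature stays non-negative and bounded.

\begin{prop}\label{prop:arch}
There is a smooth function $f\geqslant\log\sigma$ on $Y(\C)$ with the following properties. Let $\overline L'$ be obtained from $\overline L$ by multiplying the archimedean norm by $e^{-f}$. Then $c_1(\overline L')\geqslant0$, the sections $F_1$ and $F_2$ of $\overline L'$ have norm at most $1$ at all places, and
\[
\overline L'^2\leqslant\overline L^2+2n\log\sigma+Cn .
\]
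\end{prop}

\begin{proof}
Let $r(z,w)$ be the hyperbolic distance on $\HH$, and put $k(z,w)=\cosh^{-4}(r(z,w)/2)$. Write $\nabla$ and $\nabla^2=y^2(\partial_x^2+\partial_y^2)$ for the hyperbolic gradient and Laplacian in the variable $z$. A computation in polar coordinates gives
\begin{equation}\label{eq:kernel}
\int_\HH k(z,w)\,\dd\nu(w)=4\pi,\qquad|\nabla\log k|=2\tanh(r/2)\leqslant2,\qquad\nabla^2\log k=-2 .
\end{equation}
Define
\[
\Phi=\|F_1\|_\infty^2+\|F_2\|_\infty^2+\sigma^2,\qquad
\Psi(z)=\frac{3}{4\pi}\int_\HH k(z,w)\Phi(w)\,\dd\nu(w),\qquad f=\tfrac12\log\Psi .
\]
The function $\Psi$ is smooth and descends to $Y(\C)$. It satisfies $\Psi\geqslant3\sigma^2$, so that $f\geqslant\log\sigma$, and $\int\Psi\,\dd\mu=9\sigma^2$.

\emph{Pointwise bound.} Use the unit disc model centred at $z$, with coordinate $\zeta$ and Euclidean area $\dd A$. There we have
\[
k=(1-|\zeta|^2)^2,\qquad \dd\nu=\frac{4\,\dd A}{(1-|\zeta|^2)^2},\qquad \|F_i\|_\infty^2=|g(\zeta)|^2(1-|\zeta|^2)^2,
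\]
with $g$ holomorphic. Since $|g|^2$ is subharmonic,
\[
\int_\HH k\,\|F_i\|_\infty^2\,\dd\nu=4\int_{|\zeta|<1}|g|^2(1-|\zeta|^2)^2\,\dd A\geqslant\frac{4\pi}{3}|g(0)|^2 .
\]
Hence $\|F_i\|_\infty^2\leqslant\Psi$, which is the required bound at infinity.

\emph{Curvature.} For fixed $z$, let $\mathbf E$ denote the mean over $w$ for the probability measure proportional to $k(z,w)\Phi(w)\,\dd\nu(w)$. By \eqref{eq:kernel}, we have $\nabla^2k=k(|\nabla\log k|^2-2)$. Differentiating under the integral sign gives
\[
\nabla^2\log\Psi=-2+\mathbf E\,|\nabla\log k|^2-|\mathbf E\,\nabla\log k|^2 .
\]
The last two terms form a variance, which lies in $[0,4]$ by \eqref{eq:kernel}. Now
\[
c_1(\overline L)=\frac{\nu}{2\pi}=n\mu,\qquad c_1(\overline L')=\frac{2+\nabla^2\log\Psi}{4\pi}\,\nu .
\]
Therefore $0\leqslant c_1(\overline L')\leqslant2n\mu$.

\emph{Self-intersection.} Both $c_1(\overline L)/n$ and $c_1(\overline L')/n$ are probability measures bounded by $2\mu$. By Jensen's inequality, the integral of $f$ against either one is at most $\frac12\log(18\sigma^2)$. The last claim follows from (A2).
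\end{proof}

\subsection{Proof of Theorem \ref{thm:norm}}

Put $x=-\log(\kappa\sigma)$. By \eqref{eq:area}, it is enough to prove that
\begin{equation}\label{eq:goal}
x\leqslant\tfrac34\log N+O(\log\log N).
\end{equation}
We may assume that $x\geqslant0$. Propositions \ref{prop:finite} and \ref{prop:arch}, together with (A2), give
\begin{equation}\label{eq:upper}
\frac{\overline L'^2}{n}\leqslant\frac32\log N-2x+O(\log\log N),\qquad h_{\overline L'}\geqslant-x-C .
\end{equation}

Let $G=F_1-tF_2$ be the section of Lemma \ref{lem:pencil}. In $\overline L'$, its norm is at most $1$ at the finite places and at most $\ell+1$ at infinity. A zero of $G$ at which $F_2$ does not vanish has non-negative height, by (A3) applied to $F_2$. The remaining zeros have total multiplicity at most $6n/\ell$, and height at least $-x-C$. Applying (A3) to $G$, we get
\[
\frac{\overline L'^2}{n}\geqslant-\frac6\ell(x+C)-\log(\ell+1).
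\]
Comparing with \eqref{eq:upper} yields
\[
\Bigl(2-\frac6\ell\Bigr)x\leqslant\frac32\log N+O(\log\log N).
\]
Since $\ell\geqslant7+\log N$, this implies \eqref{eq:goal}. \qed

\section{Modular degrees}\label{sec:degrees}

We return to an elliptic curve $E$ of conductor $N$ with $|\M|\geqslant2$. It is modular \cite{BCDT}. Write $v_p=v_p(\Delta)$ and
\[
m=\gcd\,\{v_p,\ p-1\ :\ p\in\M\}.
\]

Let $D$ be a product of an even number of primes of $\M$, where $D=1$ is now allowed. Let $J_D$ be the Jacobian of $X_0^D(N/D)$, and let $\psi:J_D\to A_D$ be the optimal quotient isogenous to $E$. The composite $\psi\circ\psi^\vee$ is multiplication by a positive integer $\delta(D)$.

\begin{prop}\label{prop:RT}
There is an absolute constant $C$ such that
\[
\prod_{p\mid D}v_p\leqslant(Cm)^{\omega(D)}\,\frac{\delta(1)}{\delta(D)} .
\]
\end{prop}

The proof occupies the rest of this section. We write $x\sim y$ if $x/y$ is a rational number whose numerator and denominator are bounded by an absolute constant. By Mazur \cite{Ma} and Kenku \cite{Ke}, isogenous elliptic curves over $\Q$ are linked by an isogeny of degree at most $163$. In particular, for $p\in\M$, the valuation of the minimal discriminant of $A_D$ is $\sim v_p$.

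\subsection{Character groups}

Let $S$ be a product of an odd number of primes of $\M$. Let $P_S$ be the free abelian group on the ideal classes of an Eichler order of level $N/S$ in the definite quaternion algebra of discriminant $S$. It carries the diagonal pairing $\langle a,a\rangle=w_a$, where $w_a$ is half the number of units attached to the class $a$. Each $w_a$ divides $12$, and the Hecke operators prime to $N$ are self-adjoint.

By the Jacquet--Langlands correspondence and multiplicity one, the vectors with the Hecke eigenvalues of $E$ form a lattice of rank one. Let $g_S$ be a generator, and put $\xi(S)=\langle g_S,g_S\rangle$.

For $r\in\M$, let $\XX$ be the character group of the toric part of the reduction of $J_D$ at $r$. We use its standard descriptions, which respect the Hecke operators and the monodromy pairing; see \cite[\S\S3--4]{Ri1}, \cite{Bu}, \cite{RT} and \cite{Ta}.
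\begin{itemize}
\item If $r\nmid D$, then $\XX$ is the sublattice of degree zero in $P_S$, with $S=Dr$.
\item If $r\mid D$, then $J_D$ has purely toric reduction at $r$, and $\XX$ is a saturated sublattice of $P_S$, with $S=D/r$. Frobenius acts on $\XX$ as the Atkin--Lehner involution at $r$, up to sign.
\end{itemize}

Let $x$ generate the character group of $A_D$ at $r$. Then $e=\langle x,x\rangle$ is the valuation at $r$ of the minimal discriminant of $A_D$, so $e\sim v_r$. Write $\psi^*x=\pm jg_S$, where $j=j_r(D)$ is a positive integer.

The maps $\psi^*$ and $\psi_*$ on character groups are adjoint, and $\psi_*\psi^*=\delta(D)$. Also $\psi_*$ is surjective, because the quotient is optimal. Hence, as in \cite{RT,Ta},
\begin{equation}\label{eq:monodromy}
\delta(D)\,e=j^2\,\xi(S),\qquad\langle g_S,\XX\rangle=\frac ej\,\Z .
\end{equation}
In particular $j$ divides $e$.

\begin{lemma}\label{lem:eis}
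If $r\nmid D$, then $e/j\leqslant192$.
\end{lemma}

\begin{proof}
Put $i=e/j$ and $g=g_S$. By \eqref{eq:monodromy}, the integers $\langle g,a\rangle$, where $a$ runs through the ideal classes, are all congruent modulo $i$. For a prime $p\nmid N$, the divisor $T_pa$ has degree $p+1$. Therefore
\[
a_p(E)\langle g,a\rangle=\langle g,T_pa\rangle\equiv(p+1)\langle g,a\rangle\pmod i .
\]
Since $g$ is primitive, the greatest common divisor of the $\langle g,a\rangle$ divides $12$. So $i/\gcd(i,12)$ divides $\#E(\F_p)$ for all $p\nmid N$. By Katz \cite[Theorem 2]{Ka2}, it then divides the order of the rational torsion subgroup of some curve isogenous to $E$. That order is at most $16$ by Mazur \cite{Ma}.
\end{proof}

The next lemma is essentially due to Papikian and Rabinoff \cite{PR}.

\begin{lemma}\label{lem:PR}
If $r\mid D$, then $j$ divides $2(r-1)$.
\end{lemma}

\begin{proof}
Over $\overline\Q_r$, we have uniformizations $J_D=T/\Lambda$ and $A_D=\mathbf G_m/q^\Z$, where $T=\mathrm{Hom}(\XX,\mathbf G_m)$ and $\Lambda\simeq\XX$. The embedding $\psi^\vee$ lifts to a map $\iota:\mathbf G_m\to T$, which induces $\psi^*$ on the period lattices. Thus $\iota(q)=\lambda^j$ for some $\lambda\in\Lambda$.

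If $z^j=q$, then $\iota(z)\lambda^{-1}\in T[j]$. The classes of these $z$ generate $A_D[j]$. So $A_D[j]$ is contained in the subgroup $T[j]$ of $J_D[j]$.

Let $\chi$ be the cyclotomic character modulo $j$. An element $\varsigma$ of the Galois group of $\Q_r$ acts on $T[j]$ by $\pm\chi(\varsigma)$ times a power of the Atkin--Lehner involution. That involution acts on $A_D$ by $\pm1$. Hence $\varsigma$ acts on $A_D[j]$ by the scalar $\pm\chi(\varsigma)$. Taking determinants and using the Weil pairing gives $\chi^2=\chi$. So $\Q_r$ contains the $j$-th roots of unity, and the lemma follows.
\end{proof}

\subsection{Switching primes}

Put
\[
u(D)=\delta(D)\prod_{p\mid D}v_p,\qquad u(S)=\xi(S)\prod_{p\mid S}v_p,
\]
according as the number of prime factors is even or odd. By \eqref{eq:monodromy} and Lemma \ref{lem:eis}, we have for $r\in\M$
\begin{align}
u(D)&\sim u(Dr)&&\text{if }r\nmid D,\label{eq:up}\\
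u(D)&\sim j_r(D)^2\,u(D/r)&&\text{if }r\mid D.\label{eq:down}
\end{align}

Let $D>1$ and fix a prime $q\mid D$. We claim that for every $r\in\M$ there is a $D'$ divisible by $r$ such that $j_r(D')\sim j_q(D)$. This is clear for $r=q$. There are two other cases.
\begin{itemize}
\item If $r\mid D$, take $D'=D$. By \eqref{eq:up}, $u(D/q)\sim u(D/qr)\sim u(D/r)$. The claim follows from \eqref{eq:down}.
\item If $r\nmid D$, take $D'=Dr/q$. By \eqref{eq:up}, $u(D')\sim u(Dr)\sim u(D)$. Since $D'/r=D/q$, the claim again follows from \eqref{eq:down}.
\end{itemize}

Now $j_r(D')$ divides an integer which is $\sim v_r$, and it divides $2(r-1)$ by Lemma \ref{lem:PR}. Hence there is an absolute integer $C_0$ such that $j_q(D)$ divides both $C_0v_r$ and $C_0(r-1)$, for every $r\in\M$. It follows that $j_q(D)\leqslant C_0m$.

For any other prime $p\mid D$, the relations \eqref{eq:down} and \eqref{eq:up} now give
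\[
u(D)\leqslant(Cm)^2\,u(D/pq).
\]
By induction, $u(D)\leqslant(Cm)^{\omega(D)}\delta(1)$. This proves Proposition \ref{prop:RT}. \qed

\section{Tamagawa products}\label{sec:tam}

\subsection{A general bound}

Let $c_4$ be the usual invariant of a minimal equation of $E$, and put
\[
\gamma=\gamma(E)=\gcd(\Delta,c_4^3)^{1/12}.
\]
The Néron differential $\omega_E$ satisfies $\prod_p|\omega_E|_p=\gamma$. Indeed, over a field of semistable reduction, a minimal equation has either $c_4$ or its discriminant equal to a unit. Thus $\log\gamma$ is the difference between the Faltings height of $E$ over $\Q$ and its stable Faltings height. Each of these heights varies by $O(1)$ within an isogeny class, by the theorem of Mazur and Kenku. The same therefore holds for $\log\gamma$, and for the logarithm of
\[
\vol(E)=\frac i2\int_{E(\C)}\omega_E\wedge\overline{\omega}_E .
\]

Only additive primes contribute to $\gamma$. The contribution of $2$ and $3$ is bounded, because $c_4$ and $c_6$ cannot both be highly divisible in a minimal equation. Let $\mathfrak c$ be the Manin constant of the optimal curve $A_1$.

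\begin{prop}\label{prop:general}
If $s=|\M|\geqslant2$, then
\[
V(E)\ll_\eps m^s\,\bigl(\mathfrak c^2\gamma^2N^{3/2}\bigr)^{\theta(s)}N^\eps .
\]
\end{prop}

\begin{proof}
Let $D>1$ be as in Section \ref{sec:degrees}. Let $F$ be the differential on $X_0^D(N/D)$ corresponding to $\psi^*\omega_{A_D}$. Since $\psi$ extends to N\'eron models over any base field, we have $\prod_p|F|_p\leqslant\gamma(A_D)\ll\gamma$. Over $\C$, the map from the Shimura curve to $A_D$ has degree $\delta(D)$. By Theorem \ref{thm:norm},
\[
\delta(D)\,\vol(A_D)=\|F\|^2\gg_\eps\gamma^{-2}N^{-1/2-\eps}.
\]

The normalized newform $f_E$ attached to $E$ satisfies $\|f_E\|^2\ll_\eps N^{1+\eps}$; see \cite{MM}. Hence
\[
\delta(1)\,\vol(A_1)=4\pi^2\mathfrak c^2\|f_E\|^2\ll_\eps\mathfrak c^2N^{1+\eps}.
\]
The two volumes are comparable, and $C^{\omega(N)}\ll_\eps N^\eps$. So Proposition \ref{prop:RT} gives
\begin{equation}\label{eq:even}
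\prod_{p\mid D}\frac{v_p}{m}\ll_\eps\mathfrak c^2\gamma^2N^{3/2+\eps}.
\end{equation}

If $s$ is even, take $D$ to be the product of all the primes of $\M$. If $s$ is odd, omit from $D$ a prime $r$ for which $v_r$ is smallest. Then $v_r/m$ is at most the $(s-1)$-th root of the left side of \eqref{eq:even}. The proposition follows in both cases.
\end{proof}

\subsection{Semistable curves}

If $E$ is semistable, then $\gamma=1$, and $\mathfrak c=\pm1$ by \v Cesnavi\v cius \cite{Ce}. Mestre and Oesterl\'e \cite{MO} proved that if the discriminant $\Delta$ of a semistable curve is a $k$-th power, then $k\leqslant5$. For $s=1$, this gives $V(E)\leqslant5$. For $s\geqslant2$, it gives $m\leqslant5$, so that $m^s\ll_\eps N^\eps$. Since $\theta(s)\leqslant3/2$, Proposition \ref{prop:general} proves Theorem \ref{thm:main}(ii).

\subsection{Arbitrary curves}

It suffices to bound $V(E)$. Let $p\geqslant5$ be an additive prime at which either the reduction is potentially multiplicative, or $v_p(\Delta)\geqslant6$. Twist $E$ by the quadratic character of conductor $p$. The new curve either has multiplicative reduction at $p$, or satisfies $v_p(\Delta)\leqslant4$. The conductor exponents and the valuations of $\Delta$ at other primes do not change. So $N$ does not increase, and $V(E)$ does not decrease.

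We may thus assume that $v_p(\Delta)\leqslant4$ at every additive prime $p\geqslant5$. Write $N=N_{\rm m}N_{\rm a}$, where $N_{\rm m}$ is the product of the primes of $\M$. Every additive prime divides $N_{\rm a}$ at least twice, so $\gamma\ll N_{\rm a}^{1/6}$.

If $s\leqslant1$, then $V(E)\ll\log\Delta\ll N\log N$ by \cite{MP}. Suppose that $s\geqslant2$. Since $m$ divides $p-1$ for all $p\in\M$, we have $m^s\leqslant N_{\rm m}$. Also $\mathfrak c=\pm1$ by \cite[Theorem 1.1]{CLN}. Proposition \ref{prop:general} gives
\[
V(E)\ll_\eps N_{\rm m}\,N_{\rm a}^{1/2}\,N^{9/4+\eps}\leqslant N^{13/4+\eps}.
\]
This proves Theorem \ref{thm:main}(i). \qed

\section{Divisors of $abc$}\label{sec:abc}

We now prove Corollary \ref{coro:abc}. Put $R=\rad(abc)$. Since $d(abc)\leqslant2^{\omega(R)}\prod_{p\mid R}v_p(abc)$, it is enough to bound the product of the valuations. Fix $\eps>0$. We separate two cases according to the number of prime factors of $R$.

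\subsection{Many primes}

Suppose that $\omega(R)\geqslant3+3/\eps$. Permute $a,b,-c$, and change all signs if necessary, to obtain $a'+b'+c'=0$ with $a'\equiv-1\pmod4$ and $b'$ even. Let $E$ be the Frey curve
\[
y^2=x(x-a')(x+b').
\]
It is semistable away from $2$, and $N\ll R$. Every odd prime $p\mid R$ is multiplicative, with $v_p(\Delta)=2v_p(abc)$. If $32\mid abc$, then $2$ is multiplicative as well, with $v_2(\Delta)=2v_2(abc)-8$. In all cases,
\[
\prod_{p\mid R}v_p(abc)\ll V(E).
\]
We have $\gamma\ll1$. We also have $\mathfrak c\ll1$, because the Manin constant is bounded for curves that are semistable outside a fixed finite set \cite[Theorem 1.3]{Pa1}.

It remains to bound $m$. If $32\mid abc$, then $2\in\M$, so $m=1$. Otherwise put $k=m/\gcd(m,2)$. Then $|a'|$ and $|c'|$ are $k$-th powers, and $|b'|$ is $2^\alpha$ times a $k$-th power, with $1\leqslant\alpha\leqslant4$.

For a prime $p\geqslant5$ and $1\leqslant\alpha<p$, the equation $x^p+2^\alpha y^p+z^p=0$ has no solution in coprime integers with $|xyz|>1$, by Ribet \cite{Ri2} and Darmon--Merel \cite{DM}. So $k$ has no prime factor $p\geqslant5$. If $4$ or $9$ divides $k$, the triple comes from a rational point on one of finitely many smooth plane curves of degree $4$ or $9$. By Faltings \cite{Fa}, only finitely many triples arise in this way. For all the others, $k$ divides $6$. Hence $m\ll1$.

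Finally $s-1\geqslant3/\eps$, so $\frac32\theta(s)\leqslant\frac32+\frac\eps2$. Proposition \ref{prop:general} gives $V(E)\ll_\eps R^{3/2+\eps}$.

\subsection{Few primes}

Suppose that $\omega=\omega(R)<3+3/\eps$. Here we use linear forms in $p$-adic logarithms, as Pasten does \cite{Pa1}. Let $H$ be the largest of the $v_p(abc)$. For $p\mid R$, the ratio of the two terms prime to $p$, taken with a suitable sign, is a rational number $\eta\neq1$ with $v_p(\eta-1)=v_p(abc)$. Up to sign, $\eta$ is a product of powers of the primes dividing $R$, with exponents at most $H$ in absolute value. Yu's theorem \cite{Yu} gives
\[
v_p(abc)\ll_\omega p\,(\log 2R)^\omega\log(2H).
\]
Choosing $p$ with $v_p(abc)=H$ shows that $\log(2H)\ll_\omega\log2R$. Taking the product over $p\mid R$, we obtain
\[
\prod_{p\mid R}v_p(abc)\ll_\omega R\,(\log2R)^{\omega(\omega+1)}\ll_\eps R^{1+\eps}.
\]
This completes the proof of Corollary \ref{coro:abc}. \qed

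\end{document}
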